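\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\begin{document}

\title{Robinson's arrangement is the unique solution\\ of the Tammes problem for 48 points}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In 1969 Robinson constructed a set of 48 points on the sphere in which every point has five nearest neighbours, at distance $30.7627\ldots^\circ$. It has remained the best known arrangement for the Tammes problem, which asks for $N$ points whose least mutual distance is as large as possible. That problem has been solved for $N\le 14$ and for $N=24$. We solve it for $N=48$: Robinson's arrangement is optimal, and up to isometry it is the only optimal one. The proof plays the areas of Delaunay triangles against the angle sums at their vertices, and uses no computer search.
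\end{abstract}

\setcounter{section}{-1}
\section{Introduction and preliminaries}

This paper concerns the problem of Tammes \cite{Tam}: to find the largest number $d_N$ for which the unit sphere contains $N$ points at mutual distances at least $d_N$. It was solved for $N=3,4,6,12$ by Fejes T\'oth \cite{FT}; for $N=5,7,8,9$ by Sch\"utte and van der Waerden \cite{SW}; for $N=10,11$ by Danzer \cite{Dan}; and for $N=13,14$ by Musin and Tarasov \cite{MT1,MT2}, who enumerated contact graphs by computer. To our knowledge the only larger case to have been settled is $N=24$, by Robinson \cite{Rob1} in 1961. For upper bounds from semidefinite programming see Bachoc and Vallentin \cite{BV}, and for a survey see \cite{KKLS}.

In \cite{Rob2} Robinson studied the finite sets on the sphere in which each point is nearest to five others, and found such a set of 48 points. It is the putatively optimal arrangement of the tables \cite{Cohn,Slo}. We prove that it is optimal and that it is unique.

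The idea of triangulating and estimating areas from below is Fejes T\'oth's. It gives $d_{48}<31.57^\circ$. Robinson's refinement in \cite{Rob1}, which is the work closest to ours, takes into account that equilateral triangles do not in general close up around a vertex. We follow this plan. Comparison with isosceles triangles, combined with angle sums to force equality, is also the technique by which Griffiths \cite[Theorem~2.4]{Gri} characterises the octahedral hyperbolic orbifold. Two things make our estimate exact for 48 points. Areas and angles are both bounded by sums of functions of single edge lengths; and a vertex of degree five is allowed to draw on area that its neighbours do not need, in the manner of a discharging argument.

All distances are spherical, and numerical values of lengths, angles and areas are given in degrees. We write $y_+=\max(y,0)$. Consider a triangle with sides $a,b,c<\pi/2$, opposite angles $A,B,C$ and area $\Delta=A+B+C-\pi$. Put
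\[
\xi=1-\cos a,\qquad \eta=1-\cos b,\qquad \zeta=1-\cos c,\qquad t=\tan\tfrac b2\tan\tfrac c2,
\]
\[
Q=(\sin b\sin c\sin A)^2=2(\xi\eta+\eta\zeta+\zeta\xi)-\xi^2-\eta^2-\zeta^2-2\xi\eta\zeta .
\]
We regard the angles and the area as functions of $\xi,\eta,\zeta$. The cosine rule and the classical formula
\begin{equation}\label{area}
\tan\frac\Delta2=\frac{t\sin A}{1+t\cos A}
\end{equation}
give
\begin{equation}\label{deriv}
\frac{\partial A}{\partial\xi}=\frac1{\sqrt Q},\qquad
\frac{\partial\Delta}{\partial\xi}=\frac{\lambda}{2-\xi},\qquad\text{where}\quad
\lambda=\frac{\eta+\zeta-\xi}{\sqrt Q}=\frac{\cos A+t}{\sin A}.
\end{equation}
Since $t<1$, the last expression shows that $\lambda$ is a decreasing function of $a$ when $b,c$ are fixed. We call the triangle \emph{obtuse} at $A$ if $\lambda<0$. This means that the flat triangle with the same vertices is obtuse there, and it implies $A>\pi/2$. A triangle is obtuse at no more than one vertex.

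Let $0<d<\pi/4$. A set $X$ on the sphere is \emph{$d$-separated} if its points are at mutual distances at least $d$, and \emph{saturated} if moreover no point can be added. The convex hull of a saturated set of $n$ points has the origin in its interior. Dividing its faces into triangles and projecting radially gives a \emph{Delaunay triangulation} of the sphere, with vertex set $X$, with $3n-6$ edges and $2n-4$ triangles. The open cap circumscribed about a triangle contains no point of $X$, so its radius is less than $d$.

If two Delaunay triangles share a side $a$, then their values of $\lambda$ for that side satisfy
\begin{equation}\label{del}
\lambda+\lambda'\ge0 .
\end{equation}
Indeed, place the ends of the side at $(\cos\frac a2,\pm\sin\frac a2,0)$ and the third vertex at $(x_1,x_2,x_3)$. Then $\lambda\sin\frac a2=(\cos\frac a2-x_1)/|x_3|$. This is the cotangent of the dihedral angle between the flat triangle and the triangle spanned by the chord and the origin. By convexity the two dihedral angles at the chord have sum at most $\pi$.

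\section{Robinson's arrangement and the main result}

Let $\kappa=0.4621609\ldots$ be the unique positive root of
\begin{equation}\label{quintic}
16\kappa^5+16\kappa^4+4\kappa^3-\kappa-1=0 .
\end{equation}
For the rest of the paper $d,\alpha,\beta,\gamma,\delta$ are defined by
\[
\cos d=\frac{\kappa}{1-\kappa},\qquad \cos\alpha=\kappa,\qquad \cos\beta=2\kappa-1,
\]
\[
\gamma=2\pi-4\alpha-\beta,\qquad \delta=6\alpha-2\pi .
\]
Thus $\alpha$ and $\beta$ are the angles of the equilateral triangle and of the square (the regular quadrilateral) of side $d$. Numerically,
\[
d\approx30.7628^\circ,\quad \alpha\approx62.4734^\circ,\quad \beta\approx94.3402^\circ,\quad
\gamma\approx15.7664^\circ,\quad \delta\approx14.8402^\circ .
\]

There is an equilateral quadrilateral of side $d$ with angles $\alpha+\gamma$ and $2\alpha-\delta$. To see this, recall that the condition on the angles $\theta,\theta'$ of such a quadrilateral is $\tan\frac\theta2\tan\frac{\theta'}2=1/\cos d$. Here it reads $\tan\frac{3\alpha+\beta}2\tan2\alpha=(1-\kappa)/\kappa$. On substituting
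\[
\tan\frac{3\alpha}2=\frac{2\kappa+1}{2\kappa-1}\tan\frac\alpha2,\qquad
\tan2\alpha=\frac{2\kappa(1+\kappa)}{2\kappa^2-1}\tan\frac\alpha2,
\]
\[
\tan^2\frac\alpha2=\frac{1-\kappa}{1+\kappa},\qquad \tan^2\frac\beta2=\frac{1-\kappa}{\kappa},
\]
it becomes
\[
\sqrt{\kappa(1+\kappa)}\,(4\kappa^2+2\kappa-1)=1+\kappa-2\kappa^2-4\kappa^3 .
\]
Both sides are positive, and the difference of their squares is the polynomial in \eqref{quintic}. By a \emph{rhombus} we shall always mean this quadrilateral. It has \emph{narrow} corners $\alpha+\gamma$ and \emph{wide} corners $2\alpha-\delta$.

We define a \emph{Robinson tiling} to be an edge-to-edge tiling of the sphere by equilateral triangles, squares and rhombi, all of side $d$, in which each vertex is surrounded by either:
\begin{itemize}
\item[(I)] three triangles, a square and a narrow corner of a rhombus; or
\item[(II)] four triangles and a wide corner of a rhombus.
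\end{itemize}
In both cases the angles add up to $2\pi$.

For completeness we construct one. The quotients of the square, the triangle and the rhombus by their rotation groups are two monogons and a bigon, with cone points of orders $4,3,2$. Label the corner of the first monogon and the narrow corner of the bigon by $v$, and label the two remaining corners by $p$. Take two further equilateral triangles, labelled $vvp$ and $vpp$, and glue the monogons to their sides $vv$ and $pp$. We now have three bigons with corners $v,p$, which we glue cyclically to form a sphere. The vertices $v,p$ are of types (I), (II), so they are smooth points. The result is a spherical orbifold with cone orders $2,3,4$, and the round sphere covers it with degree 24. The lifted tiling is a Robinson tiling with 48 vertices, 56 triangles, 6 squares and 12 rhombi. Its vertex set $X_{48}$ is the arrangement of \cite{Rob2}.

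The set $X_{48}$ is $d$-separated. For the tiles are convex and their diagonals are longer than $d$. Each point of a side is within $d/2$ of an end of that side, and so at least $d/2$ from the vertices of the tile which are not on that side. Hence the open cap of radius $d/2$ about a vertex meets only the tiles at that vertex, and these caps are disjoint.

\begin{theorem}\label{main}
Every $d$-separated set of at least $48$ points on the sphere is congruent to $X_{48}$. In particular
\[
d_{48}=d=30.7627\ldots^\circ,
\]
and $X_{48}$ is, up to isometry, the only solution of the Tammes problem for $48$ points.
\end{theorem}

Isometries here include reflections. By \eqref{quintic}, $\cos d_{48}$ is the positive root of $34z^5+15z^4-12z^3-14z^2-6z-1$. The theorem also shows that the smallest ball which can be touched by 48 non-overlapping unit balls has radius $1/\sin\frac d2-1=2.7701\ldots$.

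\section{Angle and area inequalities for triangles}

The proof of Theorem~\ref{main} rests on comparing Delaunay triangles with isosceles triangles having legs of length $d$. Define the \emph{surplus} of a triangle $T$ with sides $a,b,c$ by
\[
e(T)=e(a,b,c)=A+B+C-3\alpha .
\]
This is the area of $T$ minus the area $3\alpha-\pi\approx7.420^\circ$ of the equilateral triangle of side $d$.

The isosceles triangle with legs $d$ and apex angle $\theta\in(0,\pi)$ has base angles $\arctan(\cot\frac\theta2/\cos d)$. So the derivative of its surplus with respect to $\theta$ is
\[
1-\frac{\cos d}{1-\sin^2d\,\sin^2(\theta/2)} ,
\]
and the surplus is a strictly concave function of $\theta$. It vanishes at $\theta=\alpha$ and at $\theta=2\alpha$, and so it is negative for $\theta>2\alpha$.

Let $m$ be the short diagonal of the rhombus and $D$ the diagonal of the square. Then $d<m<D<2d$, and $1-\cos D=2\tau$, where $\tau=1-\cos d$. For $x\in[d,D]$ write
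\[
\alpha+g(x)\qquad\text{and}\qquad \alpha-\tfrac12h(x)
\]
for the apex angle and the base angles of the triangle with legs $d$ and base $x$. Its surplus is $e(x):=g(x)-h(x)$. The functions $g,h$ are strictly increasing and vanish at $d$, and
\[
g(m)=\gamma,\qquad h(m)=\delta,\qquad g(D)=\beta-\alpha,\qquad h(D)=2\alpha-\beta=\gamma+\delta .
\]
We put
\[
e_1=e(m)=\gamma-\delta\approx0.926^\circ,\qquad e_2=e(D)=2\beta-3\alpha\approx1.260^\circ,
\]
\[
s=e_2/e_1-1\approx0.361,\qquad \gamma'=g(D)-\gamma\approx16.100^\circ .
\]
From the definitions and the numerical values we have
\begin{gather}
\alpha-4\delta=e_2+2e_1=(3+s)e_1,\qquad 2\pi-5\alpha=2\gamma+\gamma',\label{ident}\\
\tfrac15<s<\tfrac25,\qquad \gamma'>\gamma,\qquad \alpha>2\gamma+2\delta .\label{num}
\end{gather}
Finally we split $e(x)/e_1$ into a \emph{weight} $u(x)$ and a \emph{remainder} $r(x)$:
\[
u(x)=\min\{h(x)/\delta,\,1\},\qquad r(x)=e(x)/e_1-u(x).
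\]

\begin{lemma}\label{iso}
{\rm(i)} If $d\le x\le m$ then $u(x)+r(x)\ge g(x)/\gamma$.

{\rm(ii)} If $m<x<D$ then $u(x)=1$ and $r(x)>s\,(g(x)-\gamma)/\gamma'$.

{\rm(iii)} We have $r(x)\ge0$ on $[d,D]$, with equality only at $x=d$ and $x=m$.
\end{lemma}

\begin{proof}
We use that $e$ is a strictly concave function of $g$. On $[d,m]$ this gives $e/e_1\ge g/\gamma$, with equality only at the ends. That proves (i). It also proves (iii) on this interval, where $u=(g-e)/\delta$ and so $r=(\gamma e-e_1g)/(e_1\delta)$. On $[m,D]$ we have $u=1$, and $r=e/e_1-1$ takes the values $0$ and $s$ at the ends. Concavity gives (ii) and the rest of (iii).
\end{proof}

\begin{lemma}\label{add}
Let $a,b,c\in[d,D]$.

{\rm(i)} $e(a,b,c)\ge e(a,b,d)+e(c)\ge e(a)+e(b)+e(c)$.

{\rm(ii)} If two arcs of lengths $b,c$ start at one point, and their other ends are at least $d$ apart, then the angle between them is at least $\alpha-\frac12h(b)-\frac12h(c)$.
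\end{lemma}

\begin{proof}
Differentiating \eqref{deriv}, with the letters permuted, we find
\[
Q^{3/2}\Delta_{\eta\zeta}=\xi(\eta+\zeta-\xi),
\]
\[
Q^{3/2}B_{\eta\zeta}=\zeta-\xi-\eta+\xi\eta,\qquad
Q^{3/2}C_{\eta\zeta}=\eta-\xi-\zeta+\xi\zeta,
\]
and hence $Q^{3/2}A_{\eta\zeta}=\xi(2-\xi)>0$.

Triangles with sides in $[d,D]$ correspond to the points $(\xi,\eta,\zeta)$ of the cube $[\tau,2\tau]^3$. On this cube $\Delta_{\eta\zeta}\ge0$, and by symmetry $\Delta_{\xi\zeta},\Delta_{\xi\eta}\ge0$. So $e(a,b,c)-e(a,b,d)$ is non-decreasing in $a$ and in $b$. Its value at $a=b=d$ is $e(c)$. This is the first inequality of (i), and the second is a special case of the first.

In (ii) the angle is at least the angle $A(b,c)$ opposite the side $d$ in the triangle with sides $d,b,c$. As $A_{\eta\zeta}>0$,
\[
A(b,c)\ge A(b,d)+A(d,c)-A(d,d)=\alpha-\tfrac12h(b)-\tfrac12h(c).\qedhere
\]
\end{proof}

Now fix a Delaunay triangulation of a saturated $d$-separated set. We use the same letter for an edge and its length. An edge is \emph{short} if its length is less than $D$, and \emph{long} otherwise. A triangle is \emph{small} if its three sides are short, and \emph{large} otherwise. For a vertex $v$ let $k(v)$ be the number of short edges at $v$, and let $U(v)$ be the sum of their weights.

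\begin{corollary}\label{star}
If $k(v)=6+j$ with $j\ge0$ then $U(v)\ge2j+1$.
\end{corollary}

\begin{proof}
Apply Lemma~\ref{add}(ii) to each pair of consecutive short edges at $v$. The angle sum at $v$ is $2\pi$, so
\[
\sum h(x)\ge(6+j)\alpha-2\pi=\delta+j\alpha ,
\]
the sum being over the short edges at $v$. We may suppose that at most $2j$ of these have weight $1$. For those that do, $h\le\delta u+\gamma$, and for the others $h=\delta u$. So $\delta U(v)\ge\delta+j(\alpha-2\gamma)\ge(2j+1)\delta$, by \eqref{num}.
\end{proof}

Lemma~\ref{add}(i) will deal with the small triangles. For a large triangle $T$ let $W(T)$ be the sum of $1-s$ for each long side and $s+u(x)$ for each short side $x$.

\begin{theorem}\label{large}
We have $\sum e(T)/e_1\ge\sum W(T)$, both sums being over all large triangles. If equality holds then each large triangle has exactly one long side.
\end{theorem}

The proof is given at the end of Section~\ref{proofs}.

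\section{The proofs}\label{proofs}

\begin{proof}[Proof of Theorem~\ref{main}]
Enlarge the given set to a saturated set $X$ of $n\ge48$ points, and take a Delaunay triangulation. Adding up all angles and using \eqref{ident},
\begin{equation}\label{upper}
\sum_Te(T)=2\pi n-3\alpha(2n-4)=12\alpha-n\delta\le12(\alpha-4\delta)=(36+12s)e_1 .
\end{equation}
We shall prove the opposite inequality by distributing the surplus among the vertices.

The short edges at a vertex $v$ bound $k(v)$ \emph{sectors} at $v$ (none, if $k(v)=0$). A sector is \emph{closed} if it is a corner of a small triangle. Otherwise it is made up of corners of large triangles, and is \emph{open}. Let $R(v)$ be the sum of $s$ for each open sector at $v$ and $r(x)$ for each closed sector at $v$, where $x$ is the side opposite $v$ in the small triangle. Let $M$ be the number of long edges. Then
\begin{equation}\label{lower}
\sum_Te(T)/e_1\ge\sum_v\bigl(U(v)+R(v)\bigr)+2M(1-s).
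\end{equation}
Indeed, by Lemma~\ref{add}(i) and Theorem~\ref{large}, the left side is at least the sum of: $u(x)+r(x)$ for each side of a small triangle; $u(x)+s$ for each short side of a large triangle; and $1-s$ for each long side of a triangle. Each edge lies in two triangles and has two ends, so the weights add up to $\sum U(v)$. Each short side of a large triangle bounds an open sector at both of its ends, and each open sector is so bounded twice. Hence the terms $s$ are as many as the open sectors, and \eqref{lower} follows.

Give each vertex $v$ the charge $U(v)+R(v)$, and move charge by the following rule. If an edge $vw$ lies in two small triangles, whose other sides at $v$ are $x$ and $x'$, then $v$ pays to $w$ the amount
\[
\tfrac25\bigl(u(x)+u(x')-1\bigr)_+ .
\]
Let $P(v)$ be the total paid by $v$ and $I(v)$ the total it receives. We have
\begin{equation}\label{pay}
P(v)\le\tfrac25U(v)\qquad\text{and}\qquad P(v)\le\tfrac45\bigl(U(v)-1\bigr)_+ .
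\end{equation}
To see this, note that the edges $x,x'$ are distinct, and that each short edge at $v$ occurs in at most two such pairs. The first bound holds because weights are at most $1$, so that $(u+u'-1)_+\le\frac12(u+u')$. For the second, if exactly one payment is positive then $P\le\frac25(U-1)$, and if two or more are positive then $P\le\frac25(2U-2)$.

We claim that the final charge $F=U-P+R+I$ satisfies
\begin{equation}\label{vertex}
F(v)\ge s+(1-s)\bigl(k(v)-5\bigr)
\end{equation}
at every vertex. Note that $U-P$, $R$ and $I$ are all non-negative.

For $k(v)\le4$ the right side is at most $2s-1<0$, so \eqref{vertex} holds strictly.

For $k(v)=6+j$ with $j\ge1$, Corollary~\ref{star} and \eqref{pay} give
\[
F(v)\ge\tfrac35(2j+1)\ge1+\tfrac45j>1+(1-s)j ,
\]
so again \eqref{vertex} holds strictly.

For $k(v)=6$ we have $U\ge1$, and so $U-P\ge1+\frac15(U-1)\ge1$. This is \eqref{vertex}. Equality requires $U(v)=1$ and $R(v)=0$.

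For $k(v)=5$, with at least one open sector, we have $F(v)\ge\frac35U(v)+R(v)\ge s$. Equality requires $U(v)=0$ and $R(v)=s$.

There remains the case of a vertex $v$ surrounded by five small triangles, for which we show that $F(v)>s$. Let $x_1,\ldots,x_5$ be the sides opposite $v$, in cyclic order with indices mod 5, and write $g_i,u_i,r_i$ for the values of $g,u,r$ at $x_i$. Every neighbour of $v$ pays according to the rule, so
\begin{equation}\label{five}
F(v)\ge\sum r_i+\tfrac25\sum(u_i+u_{i+1}-1)_+ .
\end{equation}
In a small triangle
\[
\sin^2\frac A2=\frac{\sin^2\frac a2-\sin^2\frac{b-c}2}{\sin b\sin c}\le\frac{\sin^2\frac a2}{\sin^2d},
\]
that is, $A\le\alpha+g(a)$. The angle sum at $v$ and \eqref{ident} therefore give
\begin{equation}\label{gain}
\sum g_i\ge2\gamma+\gamma'>3\gamma .
\end{equation}

Suppose first that $x_i\le m$ for every $i$. By \eqref{five}, Lemma~\ref{iso} and \eqref{gain},
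\[
F(v)\ge\sum r_i+\tfrac45\sum u_i-2\ge\tfrac45\sum g_i/\gamma-2>\tfrac25>s .
\]
Suppose next that, say, $x_1>m$. Then $u_1=1$, so
\[
\sum(u_i+u_{i+1}-1)_+\ge u_2+u_5+(u_3+u_4-1)_+\ge\Bigl(\sum u_i-2\Bigr)_+ .
\]
Put $Z=\sum(g_i-\gamma)_+$. By Lemma~\ref{iso}(ii), the remainders of the edges longer than $m$ contribute more than $sZ/\gamma'$ to \eqref{five}. By Lemma~\ref{iso} and \eqref{gain}, the other terms contribute at least
\begin{align*}
\frac25\Bigl(\sum_{x_i\le m}r_i+\sum u_i-2\Bigr)_+
&\ge\frac25\Bigl(\sum\frac{\min(g_i,\gamma)}\gamma-2\Bigr)_+\\
&\ge\frac25\,\frac{(\gamma'-Z)_+}{\gamma}\ge s\,\frac{\gamma'-Z}{\gamma'} .
\end{align*}
So again $F(v)>s$. This proves \eqref{vertex}.

The payments do not change the total charge, and $\sum(k(v)-5)=n-12-2M$. So \eqref{lower} and \eqref{vertex} give
\[
\sum_Te(T)/e_1\ge sn+(1-s)(n-12)=n-12+12s\ge36+12s .
\]
Comparing with \eqref{upper}, we see that $n=48$, so that $X$ is the given set. Moreover equality holds in Theorem~\ref{large}, and in \eqref{vertex} at every vertex.

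\medskip
Next we show that $X$ is the vertex set of a Robinson tiling. By the conditions for equality there are only two kinds of vertex. A \emph{5-vertex} has five short edges, all of length $d$, and exactly one open sector. A \emph{6-vertex} is surrounded by six small triangles and has $U=1$. In both cases the closed sectors contribute nothing to $R$. By Lemma~\ref{iso}(iii), then, every side of a small triangle has length $d$ or $m$.

It follows that a 6-vertex lies on exactly one edge of length $m$, and both ends of such an edge are 6-vertices. The two triangles on this edge therefore form a rhombus, with its wide corners at the ends of the edge. The four remaining angles at a 6-vertex are each at least $\alpha$, and their sum is $4\alpha$. So the vertex is of type (II).

By Theorem~\ref{large} the large triangles come in pairs sharing a long edge, with all other sides short. These other sides bound open sectors, so they end at 5-vertices and have length $d$. The two triangles of a pair are thus congruent, and \eqref{del} gives $\lambda\ge0$ for the long edge. That is, its length is at most $D$, and the pair forms a square. At a 5-vertex the open sector now has angle $\beta$, and each closed sector has angle $\alpha$ or $\alpha+\gamma$. By the angle sum, $\alpha+\gamma$ occurs exactly once. So the vertex is of type (I).

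\medskip
Finally we show that any two Robinson tilings are congruent. Such a tiling contains a rhombus, and hence a square. A side of a square joins two vertices of type (I), while a side of a rhombus joins vertices of different types. So at a vertex $v$ of type (I) the square and the rhombus are separated by one triangle on one side and by two on the other. Call the single triangle the \emph{link} of $v$. It has the form $vwp$, where $vw$ is a side of the square and $vp$ is a side of the rhombus.

At a vertex of type (II) there are just two rhombus sides, and four triangles lie between them. So $pw$ is not a rhombus side, and $vwp$ is not the link of $w$. The four vertices of a square thus have their links on its four different sides. Directing each side from $v$ to $w$ as above therefore orients the boundary of the square. The oriented square determines its four links and the four rhombi at its vertices.

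Let $vpv'p'$ be the rhombus at $v$. We claim that the link of $v'$ contains $p'$. If not, it is $v'w'p$ for some $w'$, and the neighbours of $p$ are $v,w,z,w',v'$ in this order, for some $z$. Around $w$ we meet in turn the square, $vwp$, $pwz$ and the rhombus, since $vwp$ is not the link of $w$. So $wz$ is a rhombus side, and $z$ is of type (II). In the same way $w'z$ is a rhombus side. But only two triangles lie between $zw$ and $zw'$, which is a contradiction.

Consequently the half-turn about the centre of a rhombus exchanges the oriented squares at its narrow corners. So one oriented square determines all the squares and rhombi that can be reached from it by passing through narrow corners. Let $V$ be the set of their vertices. If $v\in V$ is of type (I), then its neighbours are two vertices of its square, two vertices of its rhombus, and a vertex of the rhombus at the preceding vertex of the square. All of these lie in $V$. If $p\in V$ is of type (II), then it lies on the link $vwp$ of one narrow corner $v$ of its rhombus $vpv'p'$. Its neighbours are $v,w,v'$, a neighbour of $w$ and a neighbour of $v'$, and these too lie in $V$. So $V$ is the whole vertex set, which is thus determined by one oriented square; and so is the tiling, whose edges join the points at distance $d$. Any two oriented squares of side $d$ differ by an isometry. Hence $X$ is congruent to $X_{48}$.
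\end{proof}

\begin{proof}[Proof of Theorem~\ref{large}]
Let $T$ be a large triangle with sides $a\ge b\ge c$, and put $f(T)=e(T)/e_1-W(T)$. According as $T$ has one, two or three long sides,
\[
W(T)=1+s+u(b)+u(c),\qquad 2-s+u(c),\qquad\text{or}\qquad 3-3s .
\]
Only the vertex $A$ can be obtuse. Let $\nu(T)$ be the number of long sides of $T$ that are not opposite an obtuse vertex. We show that:
\begin{enumerate}
\item[(a)] if $T$ has one long side, then $f(T)\ge0$ when $T$ is not obtuse and $f(T)\ge-(1+s)$ when $T$ is obtuse;
\item[(b)] if $T$ has two or three long sides, then $f(T)>(1+s)\nu(T)$.
\end{enumerate}

Suppose that $T$ is not obtuse. Replace each side $x$ by $\min(x,y)$, and let $y$ decrease from $a$ to $D$. The inequality $\xi\le\eta+\zeta$ and its permutations are preserved, so by \eqref{deriv} the area does not increase. With one long side, Lemmas~\ref{add}(i) and \ref{iso}(iii) now give
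\begin{equation}\label{onelong}
e(T)\ge e(D,b,c)\ge e_2+e(b)+e(c)\ge e_1W(T).
\end{equation}
The cosine rule gives $e(D,D,d)\approx4.39^\circ>4.4\,e_1$ and $e(D,D,D)\approx8.43^\circ>6e_1$. So with two long sides
\[
e(T)/e_1\ge\bigl(e(D,D,d)+e(c)\bigr)/e_1>4+s+u(c)=W(T)+2(1+s),
\]
and with three long sides $e(T)/e_1>6=W(T)+3(1+s)$.

Now suppose that $T$ is obtuse at $A$. Its circumradius $\varrho$ is less than $d$. The angle $\varphi$ between a side $x$ and the radius to an end of that side satisfies $\cos\varphi=\tan\frac x2/\tan\varrho\ge\tan\frac x2/\tan d$. So $\varphi\le\alpha-\frac12h(x)$ if $x$ is short, and $\varphi\le\beta/2$ if $x$ is long. The angle $A$ is at most the sum of these angles for $b$ and $c$.

If $b$ is long, we obtain $90^\circ<A\le\alpha+\beta/2<110^\circ$. By \eqref{area},
\[
\tan\tfrac\Delta2\ge\tan\tfrac D2\tan\tfrac d2\,\sin110^\circ>0.1045 ,
\]
so $\Delta>11.93^\circ$ and $e(T)>4.5^\circ>4.8\,e_1$. On the other hand $W(T)+(1+s)\nu(T)$ is at most $4$ if $c$ is short, and is $5-s<4.8$ if $c$ is long. This completes (b).

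If $b$ and $c$ are short, we obtain $A\le A_0:=2\alpha-\frac12h(b)-\frac12h(c)$. Open the angle from $A$ to $A_0$, keeping $b,c$ fixed. The triangle stays obtuse and so its area does not increase. Call the result $T_0$. Place the isosceles triangles with legs $d$ and bases $b,c$ side by side, with a common leg and a common apex $o$. Their bases meet at the angle $A_0$, so they span a copy of $T_0$ with circumcentre $o$. The total angle $\theta$ at $o$ is at least $2\alpha$, and it is less than $\pi$ because $T_0$ is obtuse. The two triangles therefore form a convex quadrilateral. Its other diagonal cuts it into $T_0$ and an isosceles triangle with legs $d$ and apex angle $\theta$, whose surplus is at most $0$. Hence
\[
e(T)\ge e(T_0)\ge e(b)+e(c)\ge e_1\bigl(u(b)+u(c)\bigr),
\]
which completes (a).

It remains to add up. Suppose that a long edge $a$ is the only long side of both of its triangles $T,T'$. Shorten it to $D$, keeping the other four sides fixed. Both $\lambda$ and $\lambda'$ increase, so \eqref{del} continues to hold, and by \eqref{deriv} the total area does not increase. The last two inequalities of \eqref{onelong} then give $f(T)+f(T')\ge0$. Set all such pairs aside.

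Each remaining obtuse triangle with one long side shares that side with a triangle $T'$ having two or three long sides. By \eqref{del} the side is one of those counted by $\nu(T')$. Transfer $1+s$ from $T'$ across it. By (a) and (b), every remaining triangle with one long side is left with a non-negative amount, and every triangle with more long sides with a positive amount. So $\sum f(T)\ge0$, and the inequality is strict if some triangle has more than one long side.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BV} C.~Bachoc, F.~Vallentin, \emph{New upper bounds for kissing numbers from semidefinite programming}, J. Amer. Math. Soc. 21 (2008) 909--924.

\bibitem{Cohn} H.~Cohn, \emph{Table of spherical codes}, online data set.

\bibitem{Dan} L.~Danzer, \emph{Finite point-sets on $S^2$ with minimum distance as large as possible}, Discrete Math. 60 (1986) 3--66.

\bibitem{FT} L.~Fejes T\'oth, \emph{\"Uber eine Absch\"atzung des k\"urzesten Abstandes zweier Punkte eines auf einer Kugelfl\"ache liegenden Punktsystems}, Jber. Deutsch. Math.-Verein. 53 (1943) 66--68.

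\bibitem{Gri} D.~Griffiths, \emph{At most 27 length inequalities define Maskit's fundamental domain for the modular group in genus 2}, Geom. Topol. Monogr. 1 (1998) 167--180.

\bibitem{KKLS} R.~Kusner, W.~Kusner, J.~C.~Lagarias, S.~Shlosman, \emph{Configuration spaces of equal spheres touching a given sphere: the twelve spheres problem}, arXiv:1611.10297.

\bibitem{MT1} O.~R.~Musin, A.~S.~Tarasov, \emph{The strong thirteen spheres problem}, Discrete Comput. Geom. 48 (2012) 128--141.

\bibitem{MT2} O.~R.~Musin, A.~S.~Tarasov, \emph{The Tammes problem for $N=14$}, Exp. Math. 24 (2015) 460--468.

\bibitem{Rob1} R.~M.~Robinson, \emph{Arrangement of 24 points on a sphere}, Math. Ann. 144 (1961) 17--48.

\bibitem{Rob2} R.~M.~Robinson, \emph{Finite sets of points on a sphere with each nearest to five others}, Math. Ann. 179 (1969) 296--318.

\bibitem{SW} K.~Sch\"utte, B.~L.~van der Waerden, \emph{Auf welcher Kugel haben 5, 6, 7, 8 oder 9 Punkte mit Mindestabstand Eins Platz?}, Math. Ann. 123 (1951) 96--124.

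\bibitem{Slo} N.~J.~A.~Sloane, with R.~H.~Hardin, W.~D.~Smith and others, \emph{Spherical codes}, \texttt{neilsloane.com/packings}.

\bibitem{Tam} P.~M.~L.~Tammes, \emph{On the origin of number and arrangement of the places of exit on the surface of pollen-grains}, Rec. Trav. Bot. N\'eerl. 27 (1930) 1--84.

\end{thebibliography}

\end{document}
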